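# The $D$-equivalence conjecture for moduli of sheaves on a $K3$ surface over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a smooth projective moduli space of Gieseker stable sheaves on a $K3$ surface over an arbitrary field $k$. We prove that all smooth projective minimal models of $M$ over $k$ are derived equivalent over $k$. This extends a theorem of Halpern-Leistner to every characteristic, including characteristic $2$ and supersingular surfaces. The proof has two parts. The first is a magic windows theorem that needs neither a good moduli space nor linearly reductive stabilizers. The second is an extension of the Bayer–Macrì description of the minimal models of $M$ to all fields.

---

The following conjecture is due to Bondal and Orlov [BO] and Kawamata [Ka].

**Conjecture 1** ($D$-equivalence). *Birational smooth projective varieties with trivial canonical bundle have equivalent bounded derived categories of coherent sheaves.*

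Over $\mathbb C$, Bridgeland proved it for threefolds [Br1], and Halpern-Leistner proved it for the birational class of a moduli space of sheaves on a $K3$ surface [HL]. Maulik, Shen, Yin and Zhang then treated all complex varieties of $K3^{[n]}$-type [MSYZ]. Their method has been extended to type OG10 [HS] and to generalized Kummer type [DWZ], and according to [DWZ] it now covers all known deformation types of hyperkähler manifolds.

These are theorems in characteristic $0$. Our main result removes every hypothesis on the ground field from [HL, Thm. A].

**Theorem A** (Theorem 4.1). *Let $S$ be a $K3$ surface over any field $k$, with a polarization $H$. Let $v$ be a primitive, Galois-invariant Mukai vector on $S_{\bar k}$ such that every $H$-semistable sheaf of class $v$ is stable. Let $X$ and $Y$ be smooth projective $k$-varieties with nef (for instance, trivial) canonical bundles, both birational over $k$ to the moduli space $M^H_S(v)$. Then there is a $k$-linear equivalence $\mathrm{DCoh}(X)\cong\mathrm{DCoh}(Y)$.*

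The proof has three ingredients.

1. *Weights.* We attach to a coherent complex on a quasi-smooth stack a rational function that records its weights at a point. This function controls local cohomology along attracting loci (Section 1).
2. *Windows.* We show that a subcategory defined by weight bounds restricts isomorphically to each adjacent moduli space of stable objects (Section 3).
3. *MMP.* We show that every minimal model is reached by wall-crossing (Section 4).

The last two give the following statements.

**Theorem B** (Theorem 3.1). *Let $\sigma_0$ be a Galois-invariant Bridgeland stability condition in the distinguished component. The moduli spaces $M_\sigma(v)$, for $\sigma$ generic, Galois-invariant and close to $\sigma_0$, are derived equivalent over $k$.*

**Theorem C** (Theorem 4.2). *If $v^2>0$, then every $X$ as in Theorem A is isomorphic over $k$ to a moduli space $M_\sigma(v)$ of Bridgeland stable complexes on $S$.*

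We do not settle Conjecture 1 for arbitrary Calabi–Yau varieties, and we do not treat twisted $K3$ surfaces.

### Comparison with other approaches

The method of [MSYZ, HS, DWZ] deforms kernels along twistor lines, so it is transcendental. Lifting alone does not give Theorem A either. A birational map need not lift together with $S$, and an equivalence between generic fibers does not automatically specialize.

We follow the window strategy of [HL], and we use the general theory of derived $\Theta$-strata from that paper, which holds over any base. The magic windows theorem of [HL] does need characteristic $0$. Its proof passes to étale slices over a good moduli space, and it requires stabilizers $\prod \mathrm{GL}_{n_i}$ to be linearly reductive. The later developments [PT, BPT, To2] also work in characteristic $0$ and use good moduli spaces.

Shrinking a weight polytope by parabolic induction is an idea of Špenko–Van den Bergh [SVdB] and Halpern-Leistner–Sam [HLS]. Weights of regularized fibers appear in [HL, §3.2] and in the limit categories of Pădurariu and Toda (see [To2]). What is new here is that we carry out the induction on the moduli stack itself, using only torus actions. The combinatorics then reduces to one quadratic identity, (3.5).

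For Theorem C, the outline and the reduction by spherical twists come from Bayer–Macrì [BM]. In characteristic $p$ we have no contraction morphism to work with, so we analyze the walls directly. We lift to characteristic $0$ only to obtain basic properties of individual moduli spaces, as in [Ch, FL].

### Notation

We use the conventions of [HL]. Derived stacks are built from simplicial commutative rings, and gradings are homological. $\mathrm{DCoh}$ denotes bounded complexes with coherent homology, and $f^!$ is the right adjoint of $f_*$ on quasi-coherent complexes. Functions on an attracting locus have weights $\le 0$. The baric truncation functors of [HL, Prop. 1.1.2] are written $\beta^{\ge b}$. We put $\Gamma=\mathrm{Aut}(\bar k/k)$.

## 1. Weights on quasi-smooth stacks and local cohomology

In this section we work over $\bar k$. Stacks are of finite type and have affine diagonal.

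### 1.1. Regularized characters

Let $\mathcal Y$ be a quasi-smooth derived stack, $T$ a torus, and $y:BT\to\mathcal Y$ a morphism. A *test* at $y$ is an extension of $y$ to a morphism $t:\mathrm{Spec}(B)/T\to\mathcal Y$ such that $\pi_0(B)=\bar k$ and $\mathrm{Spec}(B)\to\mathcal Y$ is quasi-smooth. Then $H_*(B)$ is a finite-dimensional exterior algebra, and $t$ has finite Tor-amplitude.

For a complex $C$ of $T$-representations, let $P(C)=\sum_i\mathrm{char}\,H_i(C)$, *without signs*. For $F\in\mathrm{DCoh}(\mathcal Y)$ we define a rational function on $T$ by
$$\mathrm{ch}_F(y)=P(t^*F)/P(B).$$
By Nakayama's lemma, it vanishes if and only if $y$ is not in the support of $F$.

**Lemma 1.1.**

1. *Suppose that $\mathrm{Aut}(y)$ is smooth, or that $y$ is a fixed point of an affine $T$-scheme. Then there is a test with $H_*(B)=\bigwedge^*H_1(\mathbb L_y)$. We call it minimal.*
2. *The function $\mathrm{ch}_F(y)$ does not depend on the test. It is preserved by quasi-smooth pullback.*
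3. *The duality $\mathbb D=R\mathcal Hom(-,\mathcal O)$ of $\mathrm{DCoh}(\mathcal Y)$ satisfies $\mathrm{ch}_{\mathbb DF}(y)(\tau)=\mathrm{ch}_F(y)(\tau^{-1})$ for $\tau\in T$.*

*Proof.* (1) By [AHR, Thm. 1.2], applied to the image of $T$ in $\mathrm{Aut}(y)$, there is a smooth morphism $Z/T\to\mathcal Y$ with $Z$ affine that takes a fixed point $z$ to $y$. It extends over the derived structure as in the proof of [HL, Thm. 2.1.1]. We call it a *chart*. Choose homogeneous functions giving a basis of $\mathfrak m_z/\mathfrak m_z^2$. The connected component of their derived zero locus that contains $z$ is a minimal test.

(2) The fiber product of two tests is a quasi-smooth affine $T$-scheme with a fixed point. A test of this fiber product maps quasi-smoothly to both. So it suffices to compare two tests related by a quasi-smooth map $\mathrm{Spec}(B')\to\mathrm{Spec}(B)$.

This map is a closed immersion. Hence $B'$ is the Koszul algebra of homogeneous elements in the maximal ideal of $\pi_0(B)=\bar k$, and these elements are zero. Thus $B'=B\otimes\bigwedge^*U$ for some representation $U$, and numerator and denominator are multiplied by the same factor. The second claim holds because a test composed with a quasi-smooth morphism is a test.

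(3) Quasi-smooth stacks are Gorenstein, so $\mathbb D$ is an involution of $\mathrm{DCoh}$. It commutes with $t^*$ by [HL, Lem. 2.4.3]. If $H_*(B)=\bigwedge^*U$, then $\mathrm{RHom}_B(C,B)$ is a shift of $C^\vee\otimes\det U$. The formula follows. $\square$

Let $\lambda$ be a cocharacter of $T$. We define
$$h_F(y,\lambda)=\mathrm{maxWt}_\lambda(t^*F)-\mathrm{maxWt}_\lambda(B),\qquad \eta(y,\lambda)=\mathrm{wt}_\lambda\det\mathbb L_y^{\lambda>0}.$$
Thus $h_F(y,\lambda)\in\mathbb Z\cup\{-\infty\}$ is the $\lambda$-degree of $\mathrm{ch}_F(y)$. Its value on a cone is at most the larger of its values on the source and the target.

If $h_F(y,\lambda)\le N$, we write $[\mathrm{ch}_F(y)]_N$ for the term of $\lambda$-degree $N$. If $h_F(y,\lambda)=N$, this is the ratio of the parts of top $\lambda$-weight of $P(t^*F)$ and $P(B)$. Otherwise it is zero.

### 1.2. Local cohomology along an attracting locus

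Let $Z$ be a quasi-smooth affine derived $T$-scheme, and let $\lambda$ be a cocharacter. Let $Z^0$ be the derived fixed locus of $\lambda$, and let $i:Z^+\hookrightarrow Z$ be the derived attracting locus [HL, Lem. 1.6.3]. Then $\mathcal O(Z^0)$ is the weight $0$ part of $\mathcal O(Z^+)$.

**Lemma 1.2.** *For $F\in\mathrm{DCoh}(Z/T)$, the function $h_F(z,\lambda)-\eta(z,\lambda)$ is bounded above on $Z^0(\bar k)$. Let $b\in\mathbb Z$ be an upper bound. Then $R\Gamma_{Z^+}(F)$ and $i^!F$ have $\lambda$-weights $\le b$, and they have the same weight $b$ part $A$. The complex $A$ lies in $\mathrm{DCoh}(Z^0/T)$, and at every $T$-fixed point $z$,*
$$\mathrm{ch}_A(z)=[\mathrm{ch}_F(z)]_{b+\eta(z,\lambda)}\big/\det\mathbb L_z^{\lambda>0}.$$

*Proof.* Choose an equivariant closed immersion $j:Z\to W$ into a representation of $T$. It is quasi-smooth, with conormal bundle $\mathcal N$, and $K=j_*F$ is perfect. At a fixed point $z$, the fiber $Z\times_W\{z\}$ is a test. Its algebra has homology $\bigwedge^*\mathcal N_z$, and the pullback of $F$ to it is the fiber $K_z$. This gives the boundedness.

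In $K$-theory, $\mathbb L_Z=\Omega_W-\mathcal N$. So the hypothesis on $b$ says that $K|_{W^0}$ has weights $\le c$, where $c=b+\mathrm{wt}_\lambda\det\Omega_W^{\lambda>0}$.

Up to a shift, $R\Gamma_{W^+}(\mathcal O_W)$ has an exhaustive increasing filtration by sums of twists of $\mathcal O_{W^+}$. The first twist is $(\det\Omega_W^{\lambda>0})^{-1}$, and all the others have smaller weight. Hence $R\Gamma_{Z^+}(F)=R\Gamma_{W^+}(K)$ has weights $\le b$. Its weight $b$ part is a shift of
$$(K|_{W^0})_c\otimes(\det\Omega_W^{\lambda>0})^{-1}.\tag{1.1}$$

The algebra $\mathcal O(Z^+)$ is obtained from $\mathcal O(Z)$ by attaching cells of positive weight, since $\mathbb L_i$ has positive weights [HL, Lem. 1.3.2]. Therefore $i^!F=\mathrm{RHom}(\mathcal O(Z^+),R\Gamma_{Z^+}F)$ has weights $\le b$, and it agrees with $R\Gamma_{Z^+}(F)$ in weight $b$.

The complex (1.1) is the pushforward of $A$ to $W^0$, so $A$ is bounded and coherent. Computing $\mathrm{ch}_A(z)$ with the test $Z^0\times_{W^0}\{z\}$ gives the formula. $\square$

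## 2. Moduli spaces of Bridgeland semistable complexes

Let $\Lambda=\mathbb Z\oplus\mathrm{NS}(S_{\bar k})\oplus\mathbb Z$ be the Mukai lattice. It is even, of signature $(2,\rho)$, and $(v(E),v(E'))=-\chi(E,E')$. We fix a primitive $\Gamma$-invariant class $v$ with $v^2=2n-2>0$.

### 2.1. Stability conditions and the moduli functor

Let $\mathrm{Stab}^\dagger$ be Bridgeland's component of the space of stability conditions on $S_{\bar k}$. We write the central charge as $Z_\sigma=(\Omega_\sigma,-)$. Using the action of $\mathbb C$, we normalize so that $Z_\sigma(v)=-1$, and we consider objects of phase $1$. We put
$$w_\sigma=\mathrm{Im}\,\Omega_\sigma\in v^\perp_{\mathbb R}.$$
We call $\sigma$ *generic* if every $\sigma$-semistable object of class $v$ is stable.

We use the following standard facts. The paper [B+] allows any characteristic. The papers [Br2, To1] are written over $\mathbb C$, but the arguments we quote use only Riemann–Roch, Serre duality, the Hodge index theorem, and boundedness of semistable sheaves [La]. See [MYY, FL] for their use in positive characteristic.

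**(S1)** [Br2, Thm. 1.1, §13] The map $\sigma\mapsto\Omega_\sigma$ is a covering onto its image $\mathcal P_0^+$. This image is a connected component of the set of $\Omega$ whose real and imaginary parts span a positive definite plane orthogonal to no $(-2)$-class. The translates of the geometric stability conditions $\sigma_{\beta,\omega}$, with $\beta,\omega$ rational, under autoequivalences and $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$ are dense.

**(S2)** [B+, §§11, 21, 22, Part V] The $\sigma$-semistable objects of class $v$ form an open substack of finite type in the stack of complexes, with affine diagonal. The stack of such objects together with a subobject of phase $1$ is proper over it. If $\sigma$ is generic, it is a $\mathbb G_m$-gerbe over a proper algebraic space $M_\sigma=M_\sigma(v)$.

**(S3)** [Br2, §9] Fix $\sigma_0$. The $\sigma_0$-semistable objects of phase $1$ form a finite length abelian category $\mathcal A$. The *mass* $m=-Z_{\sigma_0}$ is positive on its non-zero objects, and only finitely many classes of objects have mass $\le1$.

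Let $\zeta$ be a real linear form with $\zeta(v)=0$. Call $E\in\mathcal A$ of class $v$ *$\zeta$-stable* (resp. *$\zeta$-semistable*) if $\zeta<0$ (resp. $\zeta\le 0$) on its proper non-zero subobjects. For $\sigma$ close to $\sigma_0$, the $\sigma$-(semi)stable objects of class $v$ are the $\zeta$-(semi)stable objects of $\mathcal A$ for $\zeta=-(w_\sigma,-)$.

**(S4)** [B+, Thm. 21.25] Let $\theta_\sigma:v^\perp_{\mathbb R}\to\mathrm{Pic}(M_\sigma)_{\mathbb R}$ be the Mukai homomorphism, with the sign convention of [BM]. If $\sigma$ is generic and close to $\sigma_0$, then $\theta_\sigma(w_{\sigma_0})$ is nef. It has degree $0$ on any curve whose general points are S-equivalent in $\mathcal A$.

**(S5)** [Br2, §14], [To1, §6] For suitable rational multiples $\beta,\omega$ of $H$, $\sigma_{\beta,\omega}$-(semi)stability for the class $v$ coincides with Gieseker (semi)stability.

If $\sigma$ is $\Gamma$-invariant, the open substack in (S2) descends to $k$. We then regard it, and $M_\sigma$, as defined over $k$.

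**Proposition 2.1.** *Work over $\bar k$.*

1. *If $u\in\Lambda$ is non-zero, $u^2\ge-2$, and $\beta,\omega$ are rational, then there is a $\sigma_{\beta,\omega}$-semistable object of class $u$.*
2. *For generic $\sigma$, the space $M_\sigma$ is smooth and connected of dimension $2n$, with trivial canonical bundle. The map $\theta_\sigma$ is an isomorphism. There is a constant $c_n>0$, depending only on $n$, with $\theta_\sigma(x)^{2n}=c_n(x,x)^n$.*
3. *If moreover $e\in\Lambda$ satisfies $e^2=0$ and $(e,v)=1$, then a non-zero multiple of $\theta_\sigma(v^2e-v)$ is effective.*

*Proof.* In characteristic $0$ these are [BM, Thms. 2.15, 3.6 and §12]. We deduce the general case by specialization.

By (S1) we may assume $\sigma=\sigma_{\beta,\omega}$ with $\beta,\omega$ rational. Each statement involves at most four divisor classes, one of which is ample. By [Bra, Thm. 7.10], the surface lifts together with these classes to a complete discrete valuation ring $R$ of characteristic $0$.

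For $s\gg0$, the construction of [B+, Part V] extends $\sigma_{\beta,s\omega}$ to a stability condition over $R$. Stable objects on both fibers have square $\ge-2$, which gives a uniform support property along the ray $s\ge1$. So the deformation theorem [B+, Thm. 22.2] extends $\sigma$ itself over $R$.

The relative moduli stacks are universally closed over $R$, which gives (1). In case (2), stability is open, so we obtain a proper algebraic space over $R$. It is smooth, because the obstruction to deforming a stable object is detected by its determinant (see §2.2), and the determinant lifts. Connectedness, triviality of the canonical bundle, and (3) now specialize.

By smooth proper base change, $b_1(M_\sigma)=0$. Also, $\theta_\sigma$ identifies $H^2(M_\sigma,\mathbb Q_\ell)$ with $v^\perp\subset H^*(S_{\bar k},\mathbb Q_\ell)$, and the formula for $\theta_\sigma(x)^{2n}$ holds on all of that space.

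It remains to see that if $\theta_\sigma(x)$ is the class of a divisor $D$, then $x\in\Lambda\otimes\mathbb Q_\ell$. Choose $w\in v^\perp\cap\Lambda$ with $w^2>0$, and let $y\perp\Lambda$. The number $\theta_\sigma(y)\cdot D\cdot\theta_\sigma(w)^{2n-2}$ is the pairing of $y$ with an algebraic class, so it vanishes. By the polarized form of the formula above, it is a non-zero multiple of $(x,y)$. Hence $x\in\Lambda\otimes\mathbb Q_\ell$. $\square$

### 2.2. Derived structure on the moduli stack

Fix a $\Gamma$-invariant $\sigma_0$, and let $\mathcal M$ be the derived stack of $\sigma_0$-semistable objects of class $v$ [TV]. Its cotangent complex at $E$ is $(\mathrm{RHom}(E,E)[1])^\vee$, so it is quasi-smooth.

Let $\mathcal P$ be the component of the derived Picard scheme of $S$ that contains $c_1(v)$. It is the spectrum of an exterior algebra on one generator. Following [STV], we use the determinant map to define
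$$\mathcal X=\mathcal M\times_{\mathcal P}\mathrm{Spec}(k).$$

The differential $\mathrm{Ext}^2(E,E)\to H^2(\mathcal O_S)$ of the determinant is surjective, whatever the rank of $E$ and the characteristic. Indeed, it is induced by a map $\mathrm{tr}:R\mathcal Hom(E,E)\to\mathcal O_S$ that commutes with restriction to points. A non-zero fiber of $E$ has a summand $\bar k[i]$, on which $\mathrm{tr}$ is $\pm1$. So $\mathrm{tr}\neq0$, and by Serre duality $H^2(\mathrm{tr})\ne0$.

Consequently:

- $\mathcal X$ is quasi-smooth, and $H_1(\mathbb L_{\mathcal X,E})$ is a quotient of $\mathrm{Ext}^2(E,E)^\vee\cong\mathrm{End}(E)$.
- $\mathbb L_{\mathcal X}$ and $\mathbb L_{\mathcal M}$ agree in all non-zero weights.
- $\mathcal X$ is smooth and classical wherever $\mathrm{End}(E)=\bar k$.

The automorphism groups of $\mathcal X$ are smooth, so Section 1 applies. Let $\mathrm{DCoh}(\mathcal X)_0$ be the category of complexes of weight $0$ for the scalar automorphisms. For generic invariant $\sigma$ near $\sigma_0$, restriction to the stable locus gives a functor $\mathrm{DCoh}(\mathcal X)_0\to\mathrm{DCoh}(M_\sigma)$.

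## 3. The magic windows theorem

Let $\Delta$ be the finite set of $u\in\Lambda$ such that $u$ and $v-u$ are both classes of non-zero objects of $\mathcal A$. A *point of type $u$* is an object $E_1\oplus E_2\in\mathcal X(\bar k)$ with $v(E_1)=u$, together with the cocharacter of weight $1$ on $E_1$ and weight $0$ on $E_2$.

For $F\in\mathrm{DCoh}(\mathcal X)_0$, let $H_F(u)$ be the maximum of $h_F$ over all points of type $u$. It is $<\infty$ by Lemma 1.2 and quasi-compactness. We set $H_F(0)=H_F(v)=0$.

For a $\Gamma$-invariant linear form $\delta:\Lambda\to\mathbb R$ with $\delta(v)=0$, define
$$\mathfrak W(\delta)=\big\{F\in\mathrm{DCoh}(\mathcal X)_0\ \big|\ H_F(u)\le\tfrac12(u,v-u)+\delta(u)\ \text{ for all }u\in\Delta\big\}.$$
This is a stable subcategory, closed under direct summands.

**Theorem 3.1.** *Let $\sigma$ be generic, $\Gamma$-invariant and close to $\sigma_0$, and put $\zeta=-(w_\sigma,-)$. Assume that $\delta(u)\notin\frac12\mathbb Z$ for every $u\in\Delta$ with $\zeta(u)\ne0$. Then restriction is an equivalence*
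$$\mathfrak W(\delta)\xrightarrow{\ \cong\ }\mathrm{DCoh}(M_\sigma).$$
*In particular, $\mathrm{DCoh}(M_\sigma)\cong\mathrm{DCoh}(M_{\sigma'})$ over $k$ for any two such $\sigma,\sigma'$.*

For the last sentence, take $\delta$ to be a general linear combination of $\zeta$ and $\zeta'$. We prove the theorem in §3.4. In §§3.1–3.3 we assume $k=\bar k$.

### 3.1. Weights and leading terms

Consider an object $E=E_1\oplus\dots\oplus E_l$ of $\mathcal X$, with $v(E_i)=v_i$. It defines a morphism $y:BT\to\mathcal X$ with $T=\mathbb G_m^l$. Put $u_j=v_1+\dots+v_j$. For a cocharacter $\lambda=(\lambda_1\ge\dots\ge\lambda_l)$, we have
$$\eta(y,\lambda)=\sum_{i<j}(\lambda_i-\lambda_j)(v_i,v_j)=\sum_{j<l}(\lambda_j-\lambda_{j+1})(u_j,v-u_j).\tag{3.1}$$

**Lemma 3.2.** *For $F\in\mathrm{DCoh}(\mathcal X)_0$ we have $h_F(y,\lambda)\le\sum_{j<l}(\lambda_j-\lambda_{j+1})H_F(u_j)$. Terms with $\lambda_j=\lambda_{j+1}$ are omitted.*

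*Proof.* Use a minimal test. The generators of $H_*(B)$ have weights that occur in $\mathrm{End}(E)$. So $\mathrm{maxWt}_\lambda(B)$ is a linear function of $\lambda$ on the cone $\lambda_1\ge\dots\ge\lambda_l$. The function $\mathrm{maxWt}_\lambda(t^*F)$ is subadditive. Both functions are unchanged by adding a scalar cocharacter. Now write $\lambda$, modulo scalars, as a non-negative combination of the cocharacters $(1,\dots,1,0,\dots,0)$. $\square$

Fix the classes $v_i$ and integers $\lambda_1>\dots>\lambda_l$. They determine open and closed substacks of $\mathrm{Grad}(\mathcal X)$ and $\mathrm{Filt}(\mathcal X)$, with maps
$$\mathcal Z\xleftarrow{\ q\ }\mathcal S\xrightarrow{\ p\ }\mathcal X.$$
Here $\mathcal S$ parameterizes filtered objects whose graded pieces have classes $v_1,\dots,v_l$, with $E_1$ the smallest subobject. By (S2), $p$ is proper and representable. The map $q$ is quasi-smooth, because its cotangent complex along $\mathcal Z$ is $\mathbb L_{\mathcal X}^{\lambda<0}$. Write $\eta$ for the number (3.1).

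**Lemma 3.3.** *Let $F\in\mathrm{DCoh}(\mathcal X)$ satisfy $h_F(y,\lambda)\le N$ for all $y\in\mathcal Z(\bar k)$, and put $b=N-\eta$. Then $p^!F\in\mathrm{QC}(\mathcal S)^{<b+1}$, and $\beta^{\ge b}p^!F\cong q^*A$ for some $A\in\mathrm{DCoh}(\mathcal Z)$ of weight $b$. For any $y\in\mathcal Z(\bar k)$ and any torus $T\to\mathrm{Aut}(y)$ through which $\lambda$ factors,*
$$\mathrm{ch}_A(y)=[\mathrm{ch}_F(y)]_N\big/\det\mathbb L_{\mathcal X,y}^{\lambda>0}.\tag{3.2}$$

*Proof.* Choose a chart $Z/T\to\mathcal X$ at $y$, and let $\pi:Z\to\mathcal X$ be the induced map. After inverting an invariant function, we may assume that $Z^0$ is connected.

By [HL, §1.3], the induced maps $\pi^+:Z^+\to\mathcal S$ and $Z^0\to\mathcal Z$ are smooth. As $y$ varies, the maps $\pi^+$ cover $\mathcal S$, because every filtration specializes to a split one. Pullback to $Z^+/T$ commutes with baric truncation [HL, Lem. 1.1.5].

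The map $Z^+\to\mathcal S\times_{\mathcal X}Z$ is a quasi-smooth closed immersion with conormal bundle $\Omega_\pi^{\lambda>0}$. On bounded complexes, $p^!$ commutes with smooth base change [Lu, §6.4.1]. So [HL, Lem. 2.4.5] gives, up to a shift,
$$(\pi^+)^*p^!F\cong i^!\pi^*F\otimes\det\Omega_\pi^{\lambda>0}.$$
By Lemma 1.2, this module has weights $\le b$, and its weight $b$ part is bounded and coherent with character (3.2).

In particular $p^!F\in\mathrm{QC}(\mathcal S)^{<b+1}$, so $\beta^{\ge b}p^!F$ is pure of weight $b$. By [HL, Lem. 1.5.6] it equals $q^*A$ for a unique $A$ of weight $b$. In each chart, $A$ is the weight $b$ part just described. $\square$

### 3.2. Fully faithfulness

**Lemma 3.4.** *The functor in Theorem 3.1 is fully faithful.*

*Proof.* Stratify $\mathcal X$ by Harder–Narasimhan type $(v_1,\dots,v_l)$ for the slope $\zeta/m$, and order the types compatibly with their polygons. For each type with $l\ge2$, choose integers $\lambda_1>\dots>\lambda_l$.

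Over the open substack where no higher type occurs, $\mathcal S$ parameterizes exactly the Harder–Narasimhan filtrations of the given type. There $p$ is proper and injective on geometric points. It is also unramified, because
$$\mathrm{Hom}(E_i,E_j)=0\quad\text{for }i<j.\tag{3.3}$$
So it is a closed immersion, and it defines a $\Theta$-stratum.

We use the following result [HL, Prop. 2.1.3, Rem. 1.7.3], which is valid over any noetherian base. Let $F,F'$ be bounded coherent complexes, and let $p$ be the inclusion of a $\Theta$-stratum. If $p^*F\in\mathrm{QC}^{\ge c}$ and $p^!F'\in\mathrm{QC}^{<c}$, then removing the stratum does not change $\mathrm{RHom}(F,F')$.

Let $F,F'\in\mathfrak W(\delta)$. Put $\delta(\lambda)=\sum\lambda_i\delta(v_i)$ and $c=\lceil\delta(\lambda)-\eta/2\rceil$. Lemma 3.2 and (3.1) give
$$h_{F'}(y,\lambda)<\eta/2+\delta(\lambda),\qquad h_F(y,-\lambda)\le\eta/2-\delta(\lambda).$$
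The first inequality is strict because $\zeta(v_1)>0$, so that the bound on $H_{F'}(v_1)$ is not an integer. By Lemma 3.3, $p^!F'\in\mathrm{QC}^{<c}$.

Now let $y$ be a point of the center of the stratum. By (3.3), $\mathrm{End}(E)$ has $\lambda$-weights $\ge0$, and therefore so does the algebra $B$ of a minimal test. The second inequality then says that $t^*F$ has weights $\ge c$. Hence so does the fiber $F_y=t^*F\otimes_B\bar k$. By Nakayama's lemma and [HL, Lem. 1.5.4], $p^*F\in\mathrm{QC}^{\ge c}$ on the stratum. Removing the strata one at a time proves the lemma. $\square$

### 3.3. Shrinking the weights

Recall that $m(v)=1$. For $r\in\mathbb R$, put
$$g_r(u)=\tfrac12(u,v-u)+\delta(u)+r\,m(u)\,m(v-u).$$
Let $r(F)$ be the least $r\ge 0$ such that $H_F\le g_r$ on $\Delta$. Thus $F\in\mathfrak W(\delta)$ if and only if $r(F)=0$. If $r=r(F)>0$, we call $u\in\Delta$ *extremal* for $F$ when $H_F(u)=g_r(u)$.

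**Proposition 3.5.** *Let $F\in\mathrm{DCoh}(\mathcal X)_0$ have $r=r(F)>0$, and let $u$ be extremal for $F$. Take $\mathcal Z\leftarrow\mathcal S\to\mathcal X$ for the classes $(u,v-u)$ and $\lambda=(1,0)$. Put $N=H_F(u)$, and let $G=\beta^{\ge b}p^!F=q^*A$ be as in Lemma 3.3. Then*
$$F'=\mathrm{cofib}(p_*G\to F)$$
*lies in $\mathrm{DCoh}(\mathcal X)_0$ and satisfies $H_{F'}\le g_r$. The inequality is strict at $u$, and at every class that is not extremal for $F$.*

*Proof.* The complex $G$ is bounded and coherent because $q$ is quasi-smooth, and so is $p_*G$ because $p$ is proper. Both have scalar weight $0$. Let $y=(E=E'\oplus E'',\mu)$ be a point of any type $u'\in\Delta$. We estimate $h_{p_*G}(y,\mu)$.

*Step 1: Localization on the fiber of $p$.*

Choose a test $t$ at $y$, with algebra $B$, and put $\mathcal F=\mathcal S\times_{\mathcal X}\mathrm{Spec}(B)$. Then $\mathcal F$ is proper, it carries an action of $\mathbb G_m$ through $\mu$, and it is quasi-smooth over $\mathcal Z$. By base change, $t^*p_*G=R\Gamma(\mathcal F,G)$. The points of $\mathcal F$ are the exact sequences $0\to E_1\to E\to E_2\to0$ in $\mathcal A$ with $v(E_1)=u$.

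We claim that the reduced space of $\mathcal F$ has a finite equivariant map to a projective space. The category of subquotients of powers of $E$ has a projective generator $\Pi$ [De, Prop. 2.14]. The dimensions of $\mathrm{Hom}(\Pi,E_1)$ and $\mathrm{Hom}(\Pi,E_2)$ are upper semicontinuous and have constant sum, so they are locally constant. Hence $E_1\mapsto\mathrm{Hom}(\Pi,E_1)$ defines an injective equivariant morphism from $\mathcal F_{\rm red}$ to a union of Grassmannians of $\mathrm{Hom}(\Pi,E)$. This proves the claim.

Thus $\mathcal F$ is a derived scheme, and it is filtered by the attracting sets of the components of its fixed locus. Each attracting set is covered by invariant affine opens $U$, pulled back from coordinate charts, in which it equals $U^+$. By the local cohomology and Čech sequences, $R\Gamma(\mathcal F,G)$ is a finite iterated extension of shifts of complexes $R\Gamma_{U^+}(U,G)$.

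A fixed point $z\in\mathcal F$ is a graded subobject $E_1=E_1'\oplus E_1''$, with quotient $E_2=E_2'\oplus E_2''$. Let $a_1,a_2,a_3,a_4$ be the classes of $E_1',E_1'',E_2',E_2''$. Then
$$u=a_1+a_2,\qquad u'=a_1+a_3.$$
We have $\mathbb L_{p,z}=\mathrm{RHom}(E_1,E_2)^\vee$. Its part of positive $\mu$-weight is $\mathrm{RHom}(E_1',E_2'')^\vee$, which has weight $1$ and rank $-(a_1,a_4)$. So on $\mathcal F$,
$$\eta(z,\mu)=-(a_1,a_4)-\mathrm{maxWt}_\mu(B).$$
Lemmas 1.1(2) and 1.2 now give
$$h_{p_*G}(y,\mu)\le\max_z\xi(z),\qquad\text{where }\xi(z):=h_A(q(z),\mu)+(a_1,a_4).$$

*Step 2: Estimating $\xi(z)$.*

We may assume that $q(z)$ is in the support of $A$. Apply (3.2) at the point $y_z=E_1'\oplus E_1''\oplus E_2'\oplus E_2''$, with $T=\mathbb G_m^4$. The $\mu$-weight of $\det\mathbb L^{\lambda>0}$ there is $(a_1,a_4)-(a_2,a_3)$. So for $s\gg0$,
$$h_A(q(z),\mu)=h_F(y_z,s\lambda+\mu)-sN-(a_1,a_4)+(a_2,a_3).$$
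The cocharacter $s\lambda+\mu$ is $(s+1,s,1,0)$. By Lemma 3.2,
$$h_F(y_z,s\lambda+\mu)\le H_F(a_1)+(s-1)N+H_F(a_1+a_2+a_3).$$
Therefore
$$\xi(z)\le H_F(a_1)+H_F(a_1+a_2+a_3)-N+(a_2,a_3).\tag{3.4}$$

The function $g_r$ is quadratic, and expanding it gives
$$g_r(a_1)+g_r(a_1+a_2+a_3)-g_r(a_1+a_2)+(a_2,a_3)=g_r(a_1+a_3)-2r\,m(a_2)\,m(a_3).\tag{3.5}$$
Since $N=g_r(a_1+a_2)$, there are two cases.

- If $a_2\neq0$ and $a_3\ne0$, then (3.4) and (3.5) give $\xi(z)<g_r(u')$.
- If $a_2=0$ or $a_3=0$, then (3.4) reads $\xi(z)\le H_F(u')$.

This proves all the assertions except strictness at $u$.

*Step 3: The leading term cancels.*

Let $u'=u$, so that $\mu=\lambda$ and $a_2=a_3$. Then $\xi(z)<N$ at every fixed point except the point $z_0$ given by $E_1=E'$.

The complex $\mathbb L_{p,z_0}$ has no part of weight $0$. So $z_0$ is an isolated fixed point, and the derived fixed locus of $\mathcal F$ at $z_0$ is isomorphic to the derived fixed locus $\mathrm{Spec}(B^0)$ of $\mathrm{Spec}(B)$. Its attracting set is computed in a single chart $U$ whose only fixed point is $z_0$.

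By Step 1, the part of $R\Gamma(\mathcal F,G)$ of weight $N+\mathrm{maxWt}(B)$ is the complex $A_0$ that Lemma 1.2 attaches to this chart. The identity of $\mathrm{Spec}(B^0)$ is a test. So that lemma shows that $\dim H_*(A_0)/\dim H_*(B^0)$ is the coefficient of the monomial $\mathrm{ch}_G(z_0)=\mathrm{ch}_A(y)$. The leading coefficient of $P(B)$ is $\dim H_*(B^0)$. Using (3.2), we conclude that
$$[\mathrm{ch}_{p_*G}(y)]_N=[\mathrm{ch}_F(y)]_N\quad\text{for every }y\text{ of type }u.\tag{3.6}$$

By Step 2, Lemma 3.3 applies to $p_*G$, so $\beta^{\ge b}p^!p_*G=q^*A'$ for some $A'$. The counit $p_*G\to F$ induces a map $A'\to A$, which is split by the unit of the adjunction. So $A'=A\oplus A''$.

By (3.2) and (3.6), $\mathrm{ch}_{A''}$ vanishes at every point, so $A''=0$. Thus $\beta^{\ge b}p^!F'=0$. Applying (3.2) to $F'$ gives $H_{F'}(u)<N$. $\square$

### 3.4. Proof of Theorem 3.1

First let $k=\bar k$. By Lemma 3.4, it suffices to lift every coherent sheaf on $M_\sigma$ to $\mathfrak W(\delta)$. Extend such a sheaf to some $F\in\mathrm{DCoh}(\mathcal X)_0$. Suppose that $r(F)>0$, and let $u$ be extremal.

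If $\zeta(u)\ge0$, then no object in the image of $p$ is $\zeta$-stable. So the complex $F'$ of Proposition 3.5 has the same restriction to $M_\sigma$ as $F$.

If $\zeta(u)<0$, we dualize. By Lemma 1.1(3), $H_{\mathbb DF}(v-u')=H_F(u')$ for all $u'$. Replacing $\delta$ by $-\delta$ turns $g_r(v-u')$ into $g_r(u')$. So $v-u$ is extremal for $\mathbb DF$ with respect to $-\delta$, and $\zeta(v-u)>0$. We apply Proposition 3.5 to $\mathbb DF$ and dualize back.

In both cases the restriction to $M_\sigma$ is unchanged. Either $r(F)$ decreases, or it stays the same and the set of extremal classes shrinks. The positive values of $r$ lie in finitely many arithmetic progressions, because $H_F$ is integral. So we reach $\mathfrak W(\delta)$ after finitely many steps.

Now let $k$ be arbitrary. Fully faithfulness follows by flat base change. Let $C\in\mathrm{DCoh}(M_\sigma)$. Its lift to the window over $\bar k$ is defined over a finite extension $k'/k$. Let $F$ be the pushforward of this lift to $\mathcal X$.

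Then $F_{\bar k}$ is an iterated extension of $\Gamma$-conjugates of the lift. Since $\delta$ is invariant, $F\in\mathfrak W(\delta)$. Its restriction is $C^{\oplus[k':k]}$. As $\mathfrak W(\delta)$ is idempotent complete and restriction is fully faithful, $C$ lies in the essential image. $\square$

## 4. The $D$-equivalence conjecture over an arbitrary field

Let $S$, $H$ and $v$ be as in Theorem A. Put $M=M_S^H(v)$, which is projective [La].

**Theorem 4.1.** *If $X$ is a smooth projective $k$-variety with $K_X$ nef that is birational to $M$ over $k$, then $\mathrm{DCoh}(X)\cong\mathrm{DCoh}(M)$ over $k$.*

If $v^2\le0$, then $\dim M\le2$, and $X\cong M$ by uniqueness of minimal models. So we keep the assumption $v^2>0$. By (S5) there is a generic $\Gamma$-invariant stability condition $\sigma_H$ with $M=M_{\sigma_H}$.

**Theorem 4.2.** *For $X$ as in Theorem 4.1, there is a connected set $\Sigma\subset\mathrm{Stab}^\dagger$ of $\Gamma$-invariant stability conditions with the following properties. It contains $\sigma_H$, its generic members are dense in it, and $X\cong M_\sigma$ over $k$ for some generic $\sigma\in\Sigma$.*

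We prove both theorems at the end of the section, after studying a single wall-crossing.

We will use the following fact. A birational map between smooth proper algebraic spaces with trivial canonical bundles has nowhere vanishing Jacobian. It is therefore an open immersion wherever it is defined. In particular it is an isomorphism in codimension one, and it identifies the Picard groups.

### 4.1. Crossing a wall inside the movable cone

Call a nef class $\ell$ on $(M_\sigma)_{\bar k}$ *positive in codimension one* if the following two conditions hold.

- $\ell^{2n-1}\cdot D>0$ for every prime divisor $D$.
- There is an open set $U$, with complement of codimension $\ge2$, such that $\ell$ has positive degree on every curve meeting $U$.

**Proposition 4.3.** *Let $\sigma_0,\sigma_+,\sigma_-$ be $\Gamma$-invariant, with $\sigma_\pm$ generic and close to $\sigma_0$. Put $w_0=w_{\sigma_0}$. If $\ell=\theta_{\sigma_+}(w_0)$ is positive in codimension one, then there is a birational map $M_{\sigma_+}\dashrightarrow M_{\sigma_-}$ over $k$ that identifies $\theta_{\sigma_+}$ with $\theta_{\sigma_-}$.*

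*Proof.* We work over $\bar k$ until Step 4. Let $\zeta_\pm$ be the linear forms given by (S3). The classes of objects of $\mathcal A$ lie in $w_0^\perp$, which has signature $(1,\rho)$. By (S4), no point of $U$ lies on a curve of S-equivalent objects.

*Step 1: There is no $e\in\Lambda\cap w_0^\perp$ with $e^2=0$ and $(e,v)=1$.*

Otherwise Proposition 2.1(3) gives a non-zero effective divisor $D=\theta_{\sigma_+}(x)$ with $(x,w_0)=0$. By Proposition 2.1(2), $\ell^{2n-1}\cdot D=0$, contrary to the hypothesis.

*Step 2: Reduction to a minimal class* (compare [BM, §6]).

Suppose that some simple object $L\in\mathcal A$, of class $l$, has $(l,v)<0$. Non-isomorphic simple objects pair non-negatively, so $l^2<0$ and $L$ is spherical. Let $\Phi$ be the spherical twist along $L$. Both $\Phi$ and $\Phi^{-1}$ act on $\Lambda$ by the reflection $s(x)=x+(x,l)l$.

Because $L$ is simple, the defining triangles and Serre duality show that $\Phi$ and $\Phi^{-1}$ restrict to inverse equivalences
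$$\{E\in\mathcal A\mid\mathrm{Hom}(E,L)=0\}\ \rightleftarrows\ \{E\in\mathcal A\mid\mathrm{Hom}(L,E)=0\}.$$
These equivalences leave all Jordan–Hölder factors other than $L$ unchanged.

Let $\zeta=\zeta_\pm$. Since $\chi(L,E)>0$, every $\zeta$-stable $E$ has $L$ as a subobject or a quotient. So $\zeta(l)\ne0$. Put $\zeta'=\zeta\circ s$, so that $\zeta'(l)=-\zeta(l)$.

Assume $\zeta(l)>0$. Then $\mathrm{Hom}(L,E)=0$ for every $\zeta$-stable $E$. We claim that $E'=\Phi^{-1}E$ is $\zeta'$-stable. If not, there is a proper non-zero subobject $K\subset E'$ with $\zeta'(K)\ge0$. Passing to the kernel of a surjection $K\to L$ increases $\zeta'$, so we may assume $\mathrm{Hom}(K,L)=0$. Also $\mathrm{Hom}(E'/K,L)=0$. So $\Phi K$ is a proper non-zero subobject of $E$ with $\zeta(\Phi K)\ge0$, a contradiction.

The dual argument, using quotients, shows that $\Phi$ takes $\zeta'$-stable objects to $\zeta$-stable ones. If $\zeta(l)<0$, we exchange the roles of $\Phi$ and $\Phi^{-1}$.

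Thus $M_{\sigma_\pm}$ is isomorphic to the space of $(\zeta_\pm\circ s)$-stable objects of class $s(v)$. For both signs, this isomorphism intertwines the Mukai homomorphisms through $s$. The two isomorphisms also preserve S-equivalence, both within each space and between the two spaces.

The reflection $s$ fixes $w_0$, and $m(s(v))<m(v)$. After finitely many such steps we may therefore assume
$$(u,v)\ge0\quad\text{for every class }u\text{ of an object of }\mathcal A.\tag{4.1}$$
The conclusion of Step 1 still holds for the new $v$.

*Step 3: Under (4.1), every $E\in U$ is simple in $\mathcal A$.*

Suppose that $E\in U$ is not simple. Among its proper non-zero subobjects of maximal slope $\zeta_+/m$, choose one, $K$, of minimal mass. Put $Q=E/K$.

Then $K$ is stable of negative slope. The object $Q$ has positive slope, and by maximality its proper non-zero subobjects have slope at most that of $K$. So $Q$ is stable too. Hence $\mathrm{End}(K)=\mathrm{End}(Q)=\bar k$. The classes $a=v(K)$ and $a'=v(Q)$ are linearly independent, and both have square $\ge-2$.

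The stable extensions of $Q$ by $K$ form an open subset of $\mathrm{Ext}^1(Q,K)$, and they are all S-equivalent to $E$. Since $E\in U$, this family is constant. So its Kodaira–Spencer map
$$\mathrm{Ext}^1(Q,K)\to\mathrm{Ext}^1(E,K)\to\mathrm{Ext}^1(E,E)$$
is zero. The kernel of the first arrow has dimension $1$. The kernel of the second has dimension $\hom(E,Q)-1\le\hom(K,Q)$. On the other hand,
$$\mathrm{ext}^1(Q,K)=(a,a')+\hom(Q,K)+\hom(K,Q).$$
It follows that $(a,a')\le1$.

By (4.1), $a^2+(a,a')\ge0$. Since $\Lambda$ is even, $a^2\ge0$, and likewise $a'^2\ge0$. So $a$ and $a'$ are independent vectors in the closure of the positive cone of $w_0^\perp$ that contains $v$. Hence $(a,a')>\sqrt{a^2a'^2}$.

This forces $(a,a')=1$ and $a^2a'^2=0$. One of $a,a'$ is then isotropic and pairs to $1$ with $v$, which contradicts Step 1.

*Step 4: The birational map.*

A simple object is stable for every linear form. So after the reductions of Step 2, $U$ is open in both moduli spaces, and the two universal families agree on it. This gives a birational map $f:M_{\sigma_+}\dashrightarrow M_{\sigma_-}$ over $\bar k$ that identifies the Mukai homomorphisms.

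Each object $L$ in Step 2 is rigid, so it is an isolated reduced point of the space of simple complexes. It is therefore defined over the separable closure of $k$, and so is $f$.

For $E\in U$, the object $f(E)$ is the only point of $M_{\sigma_-}$ that is S-equivalent to $E$. Indeed, this is clear for simple objects, and it is preserved by Step 2. This characterization is $\Gamma$-invariant, so $f$ descends to $k$. $\square$

### 4.2. Proofs of the main theorems

*Proof of Theorem 4.2.* A volume form on $M$ gives an effective canonical divisor on $X$. On the normalized graph of $X\dashrightarrow M$, the pullback of this divisor is nef, effective and exceptional over $M$. By the negativity lemma it is zero. So $K_X$ is trivial, and $\mathrm{Pic}(X)=\mathrm{Pic}(M)$.

Put $V=(v^\perp_{\mathbb R})^\Gamma$, and identify $V$ with $\mathrm{Pic}(M)_{\mathbb R}$ by Proposition 2.1(2). The class $w_{\sigma_H}$ is ample, because by (S4) all nearby classes are nef. Let $\mathcal C\subset V$ be the convex hull of $\mathrm{Amp}(M)\cup\mathrm{Amp}(X)$. Let $\mathcal C^+$ be its intersection with the component of $\{w^2>0\}$ that contains $w_{\sigma_H}$. Both are open and convex.

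*Step 1: Construction of $\Sigma$.*

Consider the set of $\Omega\in\Lambda^\Gamma_{\mathbb C}$ that span a positive definite plane and satisfy $(\Omega,v)=-1$ and $\mathrm{Im}\,\Omega\in\mathcal C^+$. It is open in a complex affine space. It maps onto $\mathcal C^+$ with convex fibers, and this map has the section $w\mapsto-v/v^2+iw$. So the set is connected.

Remove the hyperplanes orthogonal to $(-2)$-classes. They are complex and locally finite, and they miss $\Omega_{\sigma_H}$. What remains is a connected set $\mathcal O\subset\mathcal P_0^+$ whose image in $\mathcal C^+$ is dense.

Let $\Sigma$ be the connected component of the preimage of $\mathcal O$ that contains $\sigma_H$. By (S1) it is a covering of $\mathcal O$. By uniqueness of path lifting, its members are $\Gamma$-invariant.

*Step 2: Generic stability conditions are dense in $\Sigma$.*

Take $\sigma\in\Sigma$ such that every class in $\Lambda$ orthogonal to $w_\sigma$ is orthogonal to all of $V$. Such $\sigma$ are dense.

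Suppose that $\sigma$ is not generic. Then $v=\sum u_i$, where the $u_i$ are the classes of at least two stable factors. They satisfy $u_i^2\ge-2$ and $u_i\perp V$. So the orthogonal projection of $u_i$ to $\Lambda^\Gamma_{\mathbb R}$ is $c_iv$ for some $c_i$, and the central charge of $u_i$ equals $-c_i<0$ on all of $\Sigma$.

By Proposition 2.1(1), each $u_i$ is the class of a $\sigma_H$-semistable object of phase $1$. The direct sum of these objects contradicts the genericity of $\sigma_H$.

*Step 3: Birationality.*

Call a generic $\sigma\in\Sigma$ *good* if there is a birational map $M\dashrightarrow M_\sigma$ over $k$ that identifies the Mukai homomorphisms. We claim that every generic $\sigma\in\Sigma$ is good.

Let $\sigma_0\in\Sigma$, and let $\sigma_+$ be good and close to $\sigma_0$. The class $\ell=\theta_{\sigma_+}(w_{\sigma_0})$ is nef by (S4). It is also a positive combination of strict transforms of very ample divisors on $M$ and $X$.

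Let $U$ be the open set on which $M_{\sigma_+}$, $M$ and $X$ are all isomorphic. Its complement has codimension $\ge2$, and each of these linear systems embeds $U$. So $\ell$ is big on every subvariety that meets $U$. Being nef, it is positive in codimension one.

By Proposition 4.3, every generic member of $\Sigma$ near $\sigma_0$ is good. Since $\sigma_H$ is good, the claim follows from Step 2 and the connectedness of $\Sigma$.

*Step 4: $\mathcal C^+=\mathcal C$.*

Let $\sigma\in\Sigma$ be generic, with $w_\sigma$ rational. By Step 3, (S4) and Proposition 2.1(2),
$$\mathrm{vol}_M(w_\sigma)=\theta_\sigma(w_\sigma)^{2n}=c_n(w_\sigma,w_\sigma)^n.$$
Such classes are dense in $\mathcal C^+$. By continuity of the volume, the formula holds on the closure of $\mathcal C^+$.

Every class in $\mathcal C$ is big. So $w^2>0$ on the closure of $\mathcal C^+$ in $\mathcal C$. Thus $\mathcal C^+$ is open and closed in $\mathcal C$, and the two are equal.

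*Step 5: Conclusion.*

By Steps 1, 2 and 4, there is a generic $\sigma\in\Sigma$ with $w_\sigma$ rational and in $\mathrm{Amp}(X)$. By Step 3 there is a birational map $M_\sigma\dashrightarrow X$ over $k$ that takes the nef class $\theta_\sigma(w_\sigma)$ to an ample class.

By the negativity lemma, these two classes have the same pullback to the normalized graph. So a curve in the graph that is contracted to $M_\sigma$ is also contracted to $X$, and hence there is no such curve. The map is therefore a morphism. It is an open immersion by the fact recalled before §4.1, and it is proper. So it is an isomorphism. $\square$

*Proof of Theorem 4.1.* Let $\Sigma$ be as in Theorem 4.2. By Theorem 3.1, every point of $\Sigma$ has a neighborhood whose generic members have moduli spaces that are derived equivalent over $k$. The set $\Sigma$ is connected and its generic members are dense. So $\mathrm{DCoh}(M)\cong\mathrm{DCoh}(M_\sigma)$ for every generic $\sigma\in\Sigma$, and one of these moduli spaces is $X$. $\square$
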